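\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\nconn}{\not\leftrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\Gamma_{\alpha,\beta}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{note}[theorem]{Note}
\numberwithin{equation}{section}

\begin{document}

\title{Connection Probabilities on Diestel-Leader Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Peres, Pete and Scolnicov proved that critical connection probabilities
decay exponentially on the non-unimodular Diestel-Leader graphs. We
determine the connection probabilities up to constant factors on every
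Diestel-Leader graph, for all $p$ up to and including the uniqueness
threshold $p_u$: they are comparable to a Green function of simple random
walk. In particular, the decay is exponential exactly when $p\le p_u$, and
we find its optimal rate. The result covers the lamplighter graphs, which
are therefore amenable transitive graphs with exponential decay at
criticality. On these graphs we also show that the critical cluster reaches
distance $n$ with probability of order $n^{-2}$.
\end{abstract}

\maketitle

\section{Introduction and Preliminaries}

\subsection{Introduction}

Write $\tau_p(x,y)$ for the probability that $x$ and $y$ lie in the same
cluster of bond percolation with parameter $p$. Our subject is the following
question; definitions are in Subsection \ref{sec:back}.

\begin{question}\label{q:main}
Let $G$ be a transitive graph with $p_c<1$. Does $\tau_{p_c}(x,y)$ decay
exponentially in $\dist(x,y)$? If so, at what rate, and for which $p>p_c$
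does the decay persist?
\end{question}

This refines the conjecture of Benjamini and Schramm \cite{BS} that there
are no infinite clusters at $p_c$. Peres, Pete and Scolnicov \cite{PPS}
proved both the conjecture and exponential decay at $p_c$ for the
Diestel-Leader graphs $\G$ with $\alpha>\beta$. Their argument needs
$\beta/\alpha<1$. It gives no decay for $\alpha=\beta$, when $\G$ is an
amenable Cayley graph of a lamplighter group.

The conjecture has since been proved by Hutchcroft \cite{H16} for graphs of
exponential growth, and in general in the recent preprint \cite{OA1}.
Hutchcroft's proof shows that the \emph{smallest} critical connection
probability at distance $n$ decays exponentially, but it gives no such bound
for the largest. For non-unimodular graphs he proved $p_c<p_u$ and
mean-field critical behaviour \cite{H20}, as well as exponential decay below
a threshold $p_{2\to2}\in(p_c,p_u]$, up to which $\tau_p$ is a bounded
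operator on $\ell^2$ \cite{H19,HL2}. The preprint \cite{OA2} extends these
results to all non-amenable transitive graphs. Hutchcroft and Pan \cite{HP}
showed that $p_{2\to2}=p_u$ for the product of a regular tree of degree at
least $3$ with an amenable Cayley graph, and for the lamplighter graph over
such a tree. Operator bounds of this kind fail at $p_u$, and so also at
$p_c$ when the graph is amenable.

Here we answer Question \ref{q:main} for all Diestel-Leader graphs.

Section \ref{sec:DL} proves the main result, Theorem \ref{thm:main}. It
gives matching upper and lower bounds for $\tau_p(x,y)$, uniformly in $x$,
$y$ and $p\in[p_0,p_u]$, for any $p_0>0$. One consequence is that
\[
\tau_{p_c}(x,y)\le C\alpha^{-\dist(x,y)/2}
\qquad\text{and}\qquad
\tau_{p_u}(x,y)\le C\beta^{-\dist(x,y)/2}
\]
for all $\alpha\ge\beta\ge2$, and that neither base can be improved.

Section \ref{sec:lamp} turns to the case $\alpha=\beta$. We know of no
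earlier example of an amenable transitive graph with exponential decay at
$p_c$. We deduce from the main theorem that the critical cluster has radius
at least $n$ with probability of order $n^{-2}$. On non-amenable graphs the
order is $n^{-1}$ \cite{H20,OA2}.

\subsection{Background: percolation and branching processes}
\label{sec:back}

Under $\PP_p$, each edge of a connected, locally finite, transitive graph is
open with probability $p$, independently of the others. The cluster of $x$
is $C(x)$, and $x\conn y$ means $y\in C(x)$. The thresholds $p_c$ and $p_u$
are the infima of those $p$ for which there is almost surely an infinite
cluster, respectively a unique infinite cluster. For a subgraph $D$, we write
$\tau_D(x,y)$ for the probability that $x$ and $y$ are joined by an open
path in $D$. We usually omit $p$.

We use the Harris and BK inequalities and Russo's formula freely; see
\cite{Grim}. Whenever we \emph{split} an open path, we take it to be simple
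and apply the BK inequality to its pieces. We also use the following results.
\begin{itemize}
\item The tree-graph inequality \cite{AN}:
$\PP(x\conn y,\,x\conn z)\le\sum_v\tau(x,v)\tau(v,y)\tau(v,z)$, on any graph.
\item If $A$ is increasing and depends on finitely many edges, then
$\PP_{p^\gamma}(A)\le\PP_p(A)^\gamma$ for $\gamma\ge1$
\cite[Theorem 2.38]{Grim}.
\item On every transitive graph,
\begin{equation}\label{eq:tang}
p_u=\inf\{p:\ \textstyle\inf_{x,y}\tau_p(x,y)>0\}.
\end{equation}
This is due to Lyons and Schramm \cite{LS} in the unimodular case and to
Tang \cite{Tang} in general.
\end{itemize}

\begin{lemma}\label{lem:GW}
Let $(Z_i)$ be a Galton-Watson process with $Z_0=1$, bounded offspring
distribution and mean $\mu>0$, and let $k\ge2$. With constants depending on
$k$ and the offspring distribution,
\[
\|Z_i\|_k\le C(i+1)^2\max(1,\mu)^i,\qquad
\PP(Z_i>0)\ge c\,(i+1)^{-1}\min(1,\mu)^i .
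\]
\end{lemma}

\begin{proof}
Given $Z_i$, the variable $Z_{i+1}-\mu Z_i$ is a sum of $Z_i$ independent,
bounded, centred terms. Hence
$\|Z_{i+1}\|_k\le\mu\|Z_i\|_k+C\|Z_i\|_k^{1/2}$, and so
$\|Z_{i+1}\|_k^{1/2}\le\max(1,\mu)^{1/2}\|Z_i\|_k^{1/2}+C$. This gives the
first bound. The second follows from the Cauchy-Schwarz inequality and the
variance formula, which gives $\E Z_i^2\le C(i+1)\mu^i\max(1,\mu)^i$.
\end{proof}

\subsection{The general strategy}

From \cite{PPS} we take two devices: stacking crossings of slabs into a
Galton-Watson process, and splitting paths at their extreme levels. We weight
vertices by the square root of the modular function, as in \cite{H20}.

The first step bounds the expected number of vertices reached \emph{inside}
a slab, with a subexponential loss. We attach each such vertex to the far
side of the slab by a chain of short crossings, and use Lemma \ref{lem:GW} to
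see that few of them are attached to the same point. By symmetry, this
already yields exponential decay.

The second step removes the loss. The first bound implies that an open path
has subexponentially many vertices near its endpoint. A second moment
argument then reverses the BK inequality, up to a constant, across the cuts
that come from the two trees. (For reversed inequalities of a similar type on
$\Z^d$, see \cite{PS}.)

In the last step, the resulting two-sided relations force the probabilities
of crossing a slab to behave like those in the gambler's ruin problem.

\section{Diestel-Leader graphs}\label{sec:DL}

\subsection{Definition}

Fix $\alpha\ge\beta\ge2$ and put $q=\sqrt{\alpha\beta}$. Let $T_\alpha$ be
the $(\alpha+1)$-regular tree with a distinguished end, so that each vertex
has one parent and $\alpha$ children. Let $\ell_1$ be an integer function
that increases by one from parent to child. Define $T_\beta$ and $\ell_2$ in
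the same way. The vertices of the Diestel-Leader graph $\G$ \cite{DL} are the
pairs $x=(\pi_1x,\pi_2x)\in T_\alpha\times T_\beta$ with
$\ell_1(\pi_1x)+\ell_2(\pi_2x)=0$. Two pairs are adjacent if they are
adjacent in both coordinates.

The \emph{level} of $x$ is $\ell(x)=\ell_1(\pi_1x)$. Put $L_k=\ell^{-1}(k)$
and fix $o\in L_0$. As in \cite{PPS}, larger levels are lower, so each vertex
has $\alpha$ neighbours below it and $\beta$ above it. We say that $y$ is
\emph{directly below} $x$ if some path from $x$ to $y$ only goes down. Such a
path is unique.

For vertices $x,y$, define non-negative integers $a,b,h,s$ by
\begin{gather*}
h=|\ell(x)-\ell(y)|,\qquad s=a+b+h,\\
\dist(\pi_1x,\pi_1y)=h+2a,\qquad \dist(\pi_2x,\pi_2y)=h+2b .
\end{gather*}
The \emph{type} of $(x,y)$ is $(a,b,\ell(y)-\ell(x))$. We set
\[
\sigma(x,y)=\sigma(a,b,h)=\alpha^{-a}\beta^{-b}q^{-h},\qquad
\Delta(x,y)=(\beta/\alpha)^{(\ell(y)-\ell(x))/2}.
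\]
The following facts can be read off from the two trees.
\begin{itemize}
\item A path from $x$ to $y$ must climb $a$ levels above the higher endpoint
and descend $b$ levels below the lower one. There is a geodesic made of three
monotone pieces, and $\dist(x,y)=h+2a+2b$. Thus $s\le\dist(x,y)\le2s$.
\item Pairs of end-preserving tree automorphisms with opposite level shifts
act on $\G$. They act transitively on the ordered pairs of each type.
\item For fixed $x$, the number of $y$ of type $(a,b,h)$ is between $\frac14$
and $1$ times $\alpha^{a+h}\beta^b$. It is exactly $(\alpha/\beta)^h$ times
the number of $y$ of type $(a,b,-h)$.
\end{itemize}
Consequently,
\begin{equation}\label{eq:type}
\frac14\le\sum_{y\text{ of a given type}}\Delta(x,y)\sigma(x,y)\le1,
\qquad \Delta(x,y)\sigma(x,y)\le\beta^{-s},
\end{equation}
and every function $M\ge0$ of the type satisfies the mass transport identity
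\begin{equation}\label{eq:mtp}
\sum_yM(o,y)=\sum_yM(y,o)\Delta(o,y)^2 .
\end{equation}

For $m\ge0$, write $[n]=\sinh(mn)/\sinh m$, with $[n]=n$ when $m=0$, and
\[
\Psi_m(a,b,h)=\frac{[a+h+1]\,[b+h+1]}{[a+b+h+1]^3}.
\]
Fix any $p_0\in(0,p_u)$. Unless we say otherwise, the constants $c,C$ and
those implicit in $\asymp$ are positive and depend only on
$\alpha,\beta,p_0$. A subscript indicates a further dependence.

\begin{theorem}\label{thm:main}
Let $\alpha\ge\beta\ge2$. There is a function $m:(0,p_u]\to[0,\infty)$ such
that the following hold on $\G$.
\begin{enumerate}
\item[(i)] For all $p\in[p_0,p_u]$ and all vertices $x,y$,
\[
\tau_p(x,y)\asymp\alpha^{-a}\beta^{-b}(\alpha\beta)^{-h/2}\,
\Psi_{m(p)}(a,b,h).
\]
\item[(ii)] We have $m(p)\asymp\sqrt{p_u-p}$ on $[p_0,p_u]$, and
$m(p_c)=\frac12\log(\alpha/\beta)$.
\end{enumerate}
\end{theorem}

To interpret the formula, put $\kappa_n=\sum_{i=0}^ne^{-2mi}$. For bounded
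$m$ this is of order $\min(n+1,1/m)$. Since $[n+1]=e^{mn}\kappa_n$,
\begin{equation}\label{eq:Psi}
\Psi_m(a,b,h)=e^{-m(h+2a+2b)}\,
\frac{\kappa_{a+h}\kappa_{b+h}}{\kappa_s^3}.
\end{equation}

\begin{corollary}\label{cor:main}
For each fixed $p\in(0,p_u)$ we have
$\tau_p(x,y)\asymp_p\sigma(x,y)e^{-m(p)\dist(x,y)}$, while
\[
\tau_{p_u}(x,y)\asymp\sigma(x,y)\,\frac{(a+h+1)(b+h+1)}{(a+b+h+1)^3}.
\]
For $p\in(0,p_u]$, a bound $\tau_p(x,y)\le C_p\,\rho^{\dist(x,y)}$ holds if and
only if $\rho\ge e^{-m(p)}\beta^{-1/2}$. This value is $\alpha^{-1/2}$ at
$p_c$ and $\beta^{-1/2}$ at $p_u$. For $p>p_u$ there is no decay.
\end{corollary}

\begin{proof}
Use Theorem \ref{thm:main}, \eqref{eq:Psi} and
$\sigma(x,y)\le\beta^{-\dist(x,y)/2}$, which is an equality when $a=h=0$. The
last assertion follows from \eqref{eq:tang}.
\end{proof}

\begin{note}
The arXiv version of \cite[Theorem 3.1]{PPS} states the bound at $p_c$ for
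every $\rho\in(\beta/\alpha,1)$. When $\alpha<\beta^2$, the optimal base
$\alpha^{-1/2}$ is smaller than $\beta/\alpha$. When $\alpha>\beta^2$ it is
larger, so that range has to be corrected; the pairs with $a=h=0$ violate it.
\end{note}

\subsection{Slabs and boxes}

For an interval $I\subseteq\Z$, the \emph{slab} $I$ is the subgraph induced
by the levels in $I$. The components of a slab $[i,i+n]$ are finite, and we
call them \emph{boxes} of height $n$. A box is induced by a set
$\{x:\pi_1x\in S_1,\ \pi_2x\in S_2\}$, where each of $S_1\subset T_\alpha$ and
$S_2\subset T_\beta$ consists of a root and $n$ generations of its
descendants. The root of $S_1$ corresponds to the top level and the root of
$S_2$ to the bottom level. Every bottom vertex is directly below every top
vertex.

Replacing $S_1$ and $S_2$ by subtrees with the same roots and with all leaves
in generation $n$ gives a \emph{pruned box}. Any two vertices $v,w$ of a
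pruned box $D$ are joined inside $D$ by a geodesic of $\G$. Indeed, when the
three-piece geodesic leaves the tree path from $\pi_iv$ to $\pi_iw$, it may
move to any child. By the Harris inequality,
\begin{equation}\label{eq:harnack}
\tau_D(x,v)\le p^{-\dist(v,w)}\tau_D(x,w).
\end{equation}

For $i,j\in I$ and $x\in L_i$, put
\[
g_I(i,j)=\sum_{y\in L_j}\Delta(x,y)\tau_I(x,y).
\]
Level $j$ of a box has $(\alpha/\beta)^{j-i}$ times as many vertices as level
$i$, so double counting gives $g_I(i,j)=g_I(j,i)$; for infinite $I$, take
limits. If $I=[0,n]$ with $n\le\infty$, and $u$ is a descendant of $\pi_1o$
in generation $j$, then by symmetry
\begin{equation}\label{eq:fibre}
\sum_{w:\,\pi_1w=u}\tau_I(o,w)=q^{-j}g_I(0,j).
\end{equation}

Let $t_n$ be the probability that a given top vertex and a given bottom
vertex of a box of height $n$ are connected in the box. Define
\begin{gather*}
F^-(j,k)=g_{[-j,k]}(0,-j),\qquad F^+(j,k)=g_{[-j,k]}(0,k),\\
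f_n=g_{[0,n]}(0,n)=q^nt_n .
\end{gather*}
Since $t_{n+k}\ge t_nt_k$, the limit
\[
\lambda(p)=\lim_nt_n^{1/n}=\sup_nt_n^{1/n}
\]
exists. It is non-decreasing and left-continuous in $p$. Counting paths gives
$p\le\lambda(p)\le(\alpha+\beta)p$.

We record some upper bounds. Splitting an upward crossing of $[-j,k]$ at its
first visit to $L_0$ gives
\begin{equation}\label{eq:B1}
f_{j+k}\le f_k\,F^-(j,k).
\end{equation}
Splitting a path at a highest vertex gives
\begin{align}
F^+(j,k)&\le\sum_{i=0}^jF^-(i,k)f_{i+k},\label{eq:B2}\\
g_{[0,n]}(i,j)&\le\sum_{k=0}^{\min(i,j)}F^-(i-k,n-i)F^-(j-k,n-j).
\label{eq:B3}
\end{align}
Finally, let $\ell(x)=0$ and $\ell(y)=h\ge0$. A path from $x$ to $y$ has a
range of levels $[-A,h+B]$ with $A\ge a$ and $B\ge b$. Split it at a highest
and at a lowest vertex, which may come in either order. Wherever these two
vertices lie, the middle piece contributes $t_{A+B+h}$. Since
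$t_{A+B+h}(\alpha/\beta)^{(B-A)/2}=\sigma(A,B,h)f_{A+B+h}$, we obtain
\begin{multline}\label{eq:B4}
\tau(x,y)\le\sum_{A\ge a,\,B\ge b}\sigma(A,B,h)f_{A+B+h}
\bigl\{F^-(A,h+B)F^+(A+h,B)\\
+F^+(A,h+B)F^-(A+h,B)\bigr\}.
\end{multline}

\subsection{Subexponential bounds}

Fix $R\ge1$. If $x$ is directly below $w$ at distance $iR$, cut the monotone
path between them into $i$ segments of length $R$. Call $w$ and $x$
\emph{linked} if the ends of each segment are connected in the slab of height
$R$ between them. This has probability $t_R^i$.

Distinct vertices of one level that are directly below $x$ have distinct
first coordinates, so the boxes below them are disjoint. The vertices below
$x$ that are linked to $x$ therefore form a Galton-Watson process with mean
$\alpha^Rt_R$. Likewise, those above $x$ form one with mean $\beta^Rt_R$.

\begin{lemma}\label{lem:key}
For every $p\in(0,1)$ and $\eps>0$, and all $0\le j\le n$,
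\[
q^{-j}g_{[0,n]}(0,j)\le
C_{p,\eps}\,e^{\eps n}\lambda^j\max(1,\beta\lambda)^{n-j}.
\]
\end{lemma}

\begin{proof}
Choose $R$ with $t_R\ge(e^{-\eps}\lambda)^R$, and $k\ge2$ with
$\lambda^{-1/k}\le e^\eps$. The left side increases with $n$, so after
increasing $n$ by less than $R$ we may assume that $n-j=iR$.

Let $Q$ be the box of $o$ in $[0,n]$, and let $x$ be a bottom vertex of $Q$.
Let $W$ be the set of vertices of $L_j$ directly above $x$, and let $Z_i$ be
the number of them that are linked to $x$. By \eqref{eq:fibre}, the quantity
to be bounded is $\sum_{w\in W}\tau_Q(o,w)$. If $o\conn w$ in $Q$ and $w$ is
linked to $x$, then $o\conn x$ in $Q$. The Harris and H\"older inequalities
thus give
\[
t_R^i\sum_{w\in W}\tau_Q(o,w)\le\E[Z_i;\,o\conn x\text{ in }Q]
\le\|Z_i\|_k\,t_n^{1-1/k}.
\]
We have $t_R^i\ge e^{-\eps n}\lambda^{n-j}$ and
$t_n^{1-1/k}\le e^{\eps n}\lambda^n$. Since
$\beta^Rt_R\le(\beta\lambda)^R$, Lemma \ref{lem:GW} gives
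$\|Z_i\|_k\le C_{p,\eps}(n+1)^2\max(1,\beta\lambda)^{n-j}$. This proves the
bound with $3\eps$ in place of $\eps$.
\end{proof}

The next lemma is a version of the backscattering argument used in
\cite{HP}.

\begin{lemma}\label{lem:gap}
If $\lambda(p)>1/q$, then $\lambda(p)=1$ and $\inf_{x,y}\tau_p(x,y)>0$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $p$ and $R$. Let $y$ be one of the at
least $\beta^{iR}$ vertices for which $(o,y)$ has type $(0,iR+1,0)$. Then $o$
and $y$ lie in different boxes of the slab $[0,iR]$. For $k\le i$, let $Y_k$
count the descendants $u$ of $\pi_1o$ in generation $kR$ such that both $o$
and $y$ are linked to vertices with first coordinate $u$. This is a
Galton-Watson process with mean $\alpha^Rt_R^2$. If $Y_i>0$, two more open
edges connect $o$ to $y$. Hence, by Lemma \ref{lem:GW},
\[
g_{[0,iR+1]}(0,0)\ge c\,(i+1)^{-1}\beta^{iR}\min(1,\alpha^Rt_R^2)^i .
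\]
Compare this with Lemma \ref{lem:key} for $j=0$, and let $i\to\infty$,
$\eps\to0$ and $R\to\infty$. The result is
\[
\beta\min(1,\alpha\lambda^2)\le\max(1,\beta\lambda).
\]
If $\lambda>1/q$, the left side exceeds $1$, so
$\min(1,\alpha\lambda^2)\le\lambda$. But $\alpha\lambda>\alpha/q\ge1$, so
$\alpha\lambda^2>\lambda$. Therefore $\lambda=1$.

Now choose $R$ with $\beta^Rt_R^2>1$. The process $(Y_k)$, run upwards
instead of downwards, is then supercritical. Opening at most $2R$ further
edges, we see that any two vertices with the same second coordinate are
connected, without going below their level, with probability at least $c$.

Let $x$ be directly below $o$, and let $Q$ be the box that has $o$ at its top
and $x$ at its bottom. Since $\alpha^Rt_R>1$, with probability at least $c$
the vertex $o$ is connected in $Q$ to some bottom vertex $z$. Let $v$ be a
sibling of $\pi_2x$. The vertices $(\pi_1z,v)$ and $(\pi_1x,v)$ are within
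distance $2$ of $z$ and $x$ respectively. A path between them that does not
go below their level avoids $Q$. So $\tau(o,x)\ge c^2p^4$. Any two vertices
are joined by three monotone paths, and the Harris inequality finishes the
proof.
\end{proof}

\begin{lemma}\label{lem:apriori}
We have $p_u=\max\{p:\lambda(p)\le1/q\}$. For all $p\le p_u$ and $\eps>0$,
\[
F^\pm(j,k)\le C_\eps e^{\eps(j+k)},\qquad
\tau_p(x,y)\le C_\eps e^{\eps s}\sigma(x,y).
\]
\end{lemma}

\begin{proof}
The maximum $p_*$ exists and lies in $(0,1/q]$, by the properties of
$\lambda$. At $p_*$ we have $\beta\lambda\le1$, $q\lambda\le1$ and
$f_n\le1$. Lemma \ref{lem:key} then bounds $F^-(j,k)=g_{[0,j+k]}(0,j)$. The
bounds on $F^+$ and $\tau$ follow from \eqref{eq:B2} and \eqref{eq:B4}. By
monotonicity they hold for all $p\le p_*$. In particular
$\inf\tau_{p_*}=0$, so Lemma \ref{lem:gap} and \eqref{eq:tang} give
$p_*=p_u$.
\end{proof}

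From now on $p\in[p_0,p_u]$, and we define
\[
m=m(p)=-\log\bigl(q\lambda(p)\bigr)\in[0,-\log(qp_0)].
\]
Lemma \ref{lem:apriori} and \eqref{eq:type} give, with $\delta=1/10$,
\begin{align}
\sum_{y:\,\dist(x,y)\le r}\Delta(x,y)\tau(x,y)&\le C_\eps e^{\eps r},
\label{eq:ball}\\
\sum_y\tau(x,y)^2e^{2\delta\dist(x,y)}&\le C.\label{eq:bubble}
\end{align}
For \eqref{eq:bubble}, note that the sum of $\sigma^2$ over one type is at
most $\beta^{-s}$, and that $4\delta<\log2$.

\subsection{Gluing paths}

We first show that open paths are thin near their endpoints, even after
conditioning on a very unlikely connection.

\begin{lemma}\label{lem:thin}
Let $x,w$ be vertices of a pruned box $D$. On the event that $x\conn w$ in
$D$, let $\gamma$ be an open simple path from $x$ to $w$ in $D$, chosen by any
rule. Then
\[
\sum_v\PP(x\conn w\text{ in }D,\ v\in\gamma)\,e^{-\delta\dist(v,w)}
\le C\tau_D(x,w).
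\]
\end{lemma}

\begin{proof}
Let $B$ be the set of vertices of $D$ within distance $r$ of $w$, and let
$N_r=|\gamma\cap B|$. Splitting $\gamma$ at $k$ of its vertices in $B$ gives
\[
\E\Bigl[\binom{N_r}{k};\,x\conn w\text{ in }D\Bigr]\le
\sum_{v_1,\dots,v_k\in B}\tau_D(x,v_1)\prod_{i=1}^{k-1}\tau(v_i,v_{i+1}).
\]
There are at most $(\alpha+\beta)^{r+1}$ choices of $v_1$, and
$\tau_D(x,v_1)\le p_0^{-r}\tau_D(x,w)$ by \eqref{eq:harnack}. Moreover,
$\prod_i\Delta(v_i,v_{i+1})=\Delta(v_1,v_k)\ge(\beta/\alpha)^r$, so
\eqref{eq:ball} bounds the sums over $v_2,\dots,v_k$. Writing $\E'$ for the
expectation given that $x\conn w$ in $D$, we get
\[
\E'\binom{N_r}{k}\le K^{r+1}\bigl(Ce^{\delta r/4}\bigr)^k,
\]
where $K$ and $C$ do not depend on $k$ or $r$. Fix $k$ with
$K^{1/k}\le e^{\delta/4}$. Since $N\le k+k\binom Nk^{1/k}$ for all $N\ge0$,
Jensen's inequality gives $\E'N_r\le Ce^{\delta r/2}$. Multiply by
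$e^{-\delta r}$ and sum over $r$.
\end{proof}

\begin{lemma}\label{lem:glue}
Let $D$ and $D'$ be pruned boxes with no common edge, and let $x\in D$ and
$y\in D'$. Then
\[
\tau_{D\cup D'}(x,y)\ge c\sum_{w\in D\cap D'}\tau_D(x,w)\tau_{D'}(w,y).
\]
\end{lemma}

\begin{proof}
Let $X$ count the $w\in D\cap D'$ with $x\conn w$ in $D$ and $y\conn w$ in
$D'$. The sum in the lemma is $\E X$, so it suffices to prove
$\E X^2\le C\,\E X$.

Give the edges of $D$ the lengths $2,4,8,\dots$ in some order. If $x\conn w$
in $D$, let $\gamma_w$ be the unique shortest open path from $x$ to $w$ in
$D$. These paths form a tree rooted at $x$. Let $P(w,z;v)$ be the probability
that $\gamma_w$ and $\gamma_z$ both exist and that $v$ is their last common
vertex. It is symmetric in $w$ and $z$, and we claim that
\[
P(w,z;v)\le\PP(v\in\gamma_w)\,\tau(v,z).
\]
Indeed, the event requires $v$ to be connected to $z$ without using the edges
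of $\gamma_w$. Given that a fixed path $\gamma$ is open, the event
$\{\gamma_w=\gamma\}$ is decreasing in the remaining edges. The claim thus
follows from the Harris inequality. Define $\gamma'_w$ and $P'(w,z;v')$ in the
same way for $y$ and $D'$. By independence,
\[
\E X^2=\sum_{v,v'}\ \sum_{w,z\in D\cap D'}P(w,z;v)P'(w,z;v').
\]

For fixed $v,v'$, put $d(w)=\dist(v,w)+\dist(v',w)$. At the cost of a factor
$2$, we may restrict the inner sum to $d(z)\ge d(w)$. By the Cauchy-Schwarz
inequality and \eqref{eq:bubble},
\[
\sum_{z:\,d(z)\ge d(w)}\tau(v,z)\tau(v',z)\le
e^{-\delta d(w)}\sum_z\tau(v,z)\tau(v',z)e^{\delta d(z)}
\le Ce^{-\delta d(w)} .
\]
Therefore
\[
\E X^2\le C\sum_{w\in D\cap D'}
\Bigl(\sum_v\PP(v\in\gamma_w)e^{-\delta\dist(v,w)}\Bigr)
\Bigl(\sum_{v'}\PP(v'\in\gamma'_w)e^{-\delta\dist(v',w)}\Bigr),
\]
which is at most $C\,\E X$ by Lemma \ref{lem:thin}.
\end{proof}

\subsection{Crossing a slab}

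Exchanging the two trees exchanges up and down, $\alpha$ and $\beta$, and
$F^-$ and $F^+$. It preserves $\sigma$, $\Delta$, $f_n$ and the estimates in
Lemmas \ref{lem:apriori} and \ref{lem:glue}. The arguments of this subsection
make no other use of $\alpha\ge\beta$, so each statement comes with a
\emph{mirror image}.

We apply Lemma \ref{lem:glue} in two ways. In both, $Q$ is a box of the slab
$[0,n]$, with trees $S_1$ and $S_2$.

First, suppose that $x,y\in Q$ lie in different boxes of $[1,n]$. Then
$\pi_1x$ and $\pi_1y$ lie in the branches of $S_1$ through distinct children
$u_x$ and $u_y$ of the root. Prune $S_1$ down to one or the other of these
branches, keeping the root. This gives two edge-disjoint pruned boxes that
share the top level. For each $v\in S_2$ with $\ell_2(v)=-1$, the vertices
$(u_x,v)$ and $(u_y,v)$ have a common neighbour in the top level, and distinct
$v$ give distinct neighbours. Hence
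\begin{equation}\label{eq:turn}
\tau_Q(x,y)\ge c\sum_v\tau_{[1,n]}\bigl(x,(u_x,v)\bigr)\,
\tau_{[1,n]}\bigl((u_y,v),y\bigr).
\end{equation}
In particular,
\begin{equation}\label{eq:turn2}
\tau_Q(x,y)\ge c\,t_{n-1}\sum_{z\in L_1}\tau_{[1,n]}(x,z)
\qquad\text{if also }y\in L_n .
\end{equation}

Second, suppose that $o\in Q$. Take $u\in S_1$ in generation $j<n$, and a
child $u'$ of $u$. Let $D$ be obtained from $Q$ by removing $u'$ and its
descendants from $S_1$. Let $D'$ be the part of $Q$ that lies over $u$ and
the removed vertices; it is a pruned box of $[j,n]$. If $y$ is a bottom vertex
of $D'$, then $\tau_{D'}(w,y)\ge p\,t_{n-j-1}$ for every $w\in D\cap D'$.
Since $\tau_Q(o,y)=t_n$, Lemma \ref{lem:glue} gives
\begin{equation}\label{eq:enter}
\sum_{w:\,\pi_1w=u}\tau_D(o,w)\le C\,\frac{t_n}{t_{n-j-1}} .
\end{equation}

\begin{lemma}\label{lem:fibre}
Put $H_j=g_{[0,\infty)}(0,j)=\sup_kF^-(j,k)$. Then $H_j\le C_\eps e^{\eps j}$
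for every $\eps>0$, and
\[
\Phi:=\sum_{w:\,\pi_1w=\pi_1o}\tau(o,w)\le C .
\]
\end{lemma}

\begin{proof}
By monotonicity we may take $p=p_u$. For $j=0$, the left side of
\eqref{eq:enter} is at least $p^2g_{[1,n]}(1,1)$: step down into a retained
branch, move inside $[1,n]$, and step back up. This lower bound increases to
$p^2H_0$ as $n\to\infty$, while $\liminf t_n/t_{n-1}\le\lambda\le1$. So
$H_0<\infty$. Appending a monotone path shows that
$H_j\le C^jH_0<\infty$.

If $(o,y)$ has type $(0,n+1,0)$, the mirror image of \eqref{eq:turn2} gives
$\tau_{[0,\infty)}(o,y)\ge c\,\alpha^nt_n^2$. There are at least $\beta^n$
such $y$. Hence $\sum_nf_n^2\le CH_0$, and so
$\eta_j:=\sum_{n>j}f_n^2\to0$.

A path from $o$ to $L_j$ in $[0,\infty)$ either stays in $[0,2j]$ or has a
lowest level $n>2j$. In the second case we split it at a lowest vertex. Then
\eqref{eq:B2} and the Cauchy-Schwarz inequality give
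\begin{align*}
H_j&\le F^-(j,j)+\sum_{n>2j}f_nF^+(j,n-j)\\
&\le F^-(j,j)+\sum_{i=0}^jH_i\sum_{n>2j}f_nf_{n-j+i}
\ \le\ C_\eps e^{\eps j}+\eta_j\sum_{i=0}^jH_i .
\end{align*}
Let $M_j=\max_{i\le j}e^{-\eps i}H_i$. Once $\eta_j\le(1-e^{-\eps})/2$, we
have $e^{-\eps j}H_j\le C_\eps+M_j/2$. Thus $(M_j)$ is bounded, which is the
first claim.

For the second, split a path from $o$ to $w$ at a highest vertex, say in
$L_{-j}$. By \eqref{eq:fibre},
\[
\Phi\le\sum_j(\beta/\alpha)^{j/2}H_j\cdot q^{-j}H_j
=\sum_j\alpha^{-j}H_j^2<\infty. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:ratio}
For all $j,k\ge0$, we have $f_{k+1}\asymp f_k$,
\[
F^-(j,k)\asymp\frac{f_{j+k}}{f_k},\qquad
F^+(j,k)\asymp\frac{f_{j+k}}{f_j}\asymp\frac1{f_k}\sum_{i=0}^jf_{i+k}^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:B1}, $pqf_k\le f_{k+1}\le H_1f_k$. The lower bound on $F^-$ is
\eqref{eq:B1} itself, and the upper bound is trivial for $k=0$. For $k\ge1$,
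take $n=j+k$ in \eqref{eq:enter}. Split a path in $Q$ from $o$ to
$\pi_1^{-1}(u)$ at its first visit to this set. The first piece stays in $D$,
so \eqref{eq:fibre} gives
\[
q^{-j}F^-(j,k)\le\Phi\sum_{w:\,\pi_1w=u}\tau_D(o,w)
\le C\,\frac{t_{j+k}}{t_{k-1}} .
\]
This is the upper bound on $F^-$. The first estimate for $F^+$ is the mirror
image.

For $0\le i\le j$, there are at least $\alpha^{i+k}$ vertices $y$ for which
$(o,y)$ has type $(i+1,0,k)$. For each of them, \eqref{eq:turn2} gives
\[
\tau_{[-i-1,k]}(o,y)\ge c\,t_{i+k}(\beta/\alpha)^{i/2}F^-(i,k).
\]
Multiplying by $\Delta(o,y)=(\beta/\alpha)^{k/2}$ and summing, we obtain
\[
F^+(j+1,k)\ge c\sum_{i=0}^jF^-(i,k)f_{i+k}.
\]
We already know that $F^+(j+1,k)\asymp F^+(j,k)$. So \eqref{eq:B2} is sharp up
to a constant, and the last estimate follows.
\end{proof}

These relations determine $f_n$.

\begin{lemma}\label{lem:ruin}
For all $n,j,k\ge0$,
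\[
f_n\asymp\frac1{[n+1]},\qquad
F^-(j,k)\asymp\frac{[k+1]}{[j+k+1]},\qquad
F^+(j,k)\asymp\frac{[j+1]}{[j+k+1]}.
\]
\end{lemma}

\begin{proof}
Write $f_n=e^{-mn}/\psi_n$. By the definition of $m$, we have
$\psi_n^{1/n}\to1$. Hence, for every fixed $j$,
\begin{equation}\label{eq:liminf}
\liminf_{k\to\infty}\frac{\psi_k}{\psi_{j+k}}\le1,\qquad
\liminf_{k\to\infty}\frac{\psi_{j+k}}{\psi_k}\le1 .
\end{equation}
The quantity $e^{mj}F^-(j,k)\asymp\psi_k/\psi_{j+k}$ increases with $k$. The
first inequality in \eqref{eq:liminf} therefore gives $\psi_k\le C\psi_{j+k}$
for all $j$ and $k$. The last estimate of Lemma \ref{lem:ratio} reads
\[
\psi_j\asymp\psi_k\psi_{j+k}\sum_{i=0}^je^{-2mi}\psi_{i+k}^{-2}.
\]
Since $c\psi_k\le\psi_{i+k}\le C\psi_{j+k}$ in this sum,
\[
c\,\kappa_j\,\frac{\psi_k}{\psi_{j+k}}\le\psi_j\le
C\kappa_j\,\frac{\psi_{j+k}}{\psi_k}\qquad\text{for all }k .
\]
The second inequality in \eqref{eq:liminf} now gives $\psi_j\asymp\kappa_j$,
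that is, $f_j\asymp1/[j+1]$. The other two estimates follow from Lemma
\ref{lem:ratio}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
We may assume that $\ell(x)\le\ell(y)$. For $n\ge1$ and $i\ge0$ we have
$e^{mi}\le[n+i]/[n]\le(i+1)e^{mi}$, so
$\Psi_m(a+i,b+j,h)\le(i+1)(j+1)\Psi_m(a,b,h)$. Therefore
\begin{equation}\label{eq:sum}
\sum_{A\ge a,\,B\ge b}\sigma(A,B,h)\Psi_m(A,B,h)\asymp
\sigma(a,b,h)\Psi_m(a,b,h).
\end{equation}
By Lemma \ref{lem:ruin}, each term of \eqref{eq:B4} is at most a constant
times the corresponding term of \eqref{eq:sum}. This proves the upper bound.

For the lower bound, we first reduce to $a,b\ge1$. If $a=0$, replace $\pi_1x$
by a sibling. If $b=0$, replace $\pi_2y$ by a sibling. Each replacement moves
a vertex by distance $2$, changes $a$ or $b$ from $0$ to $1$, and changes both
sides of the estimate by bounded factors.

Let $Q$ be the smallest box containing $x$ and $y$, and shift its levels to
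$[0,s]$. Apply \eqref{eq:turn}, keeping only those $v$ for which $(u_x,v)$
lies in the box of $x$ in $[1,s-1]$. For such $v$, the vertices $v$ and
$\pi_2y$ lie in different branches of $S_2$. Thus $(u_y,v)$ and $y$ lie in
different boxes of $[1,s-1]$, and the mirror image of \eqref{eq:turn2}
applies to them in the slab $[1,s]$. We obtain
\begin{align*}
\tau(x,y)&\ge c\,t_{s-2}\sum_{z\in L_1}\tau_{[1,s-1]}(x,z)
\sum_{z'\in L_{s-1}}\tau_{[1,s-1]}(y,z')\\
&=c\,\sigma(a-1,b-1,h)\,f_{s-2}\,F^-(a-1,h+b-1)\,F^+(a+h-1,b-1).
\end{align*}
By Lemma \ref{lem:ruin}, this is of order $\sigma(a,b,h)\Psi_m(a,b,h)$.
\end{proof}

\subsection{The rate of decay}

To estimate $m(p)$, we use the tilted susceptibility of \cite{H20},
\[
\tilde\chi(p)=\E_p|C(o)|_\Delta,\qquad\text{where}\quad
|K|_\Delta=\sum_{y\in K}\Delta(o,y).
\]
By Theorem \ref{thm:main}(i) and \eqref{eq:type},
\begin{equation}\label{eq:chim}
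\tilde\chi(p)\asymp\sum_{a,b,h}\Psi_m(a,b,h)\asymp m^{-2},
\end{equation}
with all three quantities infinite when $m=0$. For the last upper bound, use
$\Psi_m\le e^{-ms}/\kappa_s$, from \eqref{eq:Psi}. For the last lower bound,
keep the terms with $a,b\le h\le1/m$, each of which is at least $c/(h+1)$.

The following lemma adapts the argument of Aizenman and Newman \cite{AN} to
the tilted setting, with the open triangle treated as in \cite{Koz}.

\begin{lemma}\label{lem:chi}
For $p\in[p_0,p_u)$ we have $\tilde\chi(p)\asymp(p_u-p)^{-1}$, and
$\tilde\chi(p_u)=\infty$.
\end{lemma}

\begin{proof}
Let $p\le p_u<p'$ and $\eta=(p'-p)/(1-p)$. A $p'$-configuration is the union
of a $p$-configuration and an independent $\eta$-configuration. Split paths at
the edges that are not $p$-open. Since $\sum_{y\sim o}\Delta(o,y)=2q$, this
gives
\begin{equation}\label{eq:sprinkle}
\tilde\chi(p')\le\sum_{k\ge0}(2q\eta)^k\tilde\chi(p)^{k+1}.
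\end{equation}
The left side is infinite, because $f_n$ is unbounded at $p'$. Letting
$p'\downarrow p_u$ gives $\tilde\chi(p)\ge c/(p_u-p)$ and
$\tilde\chi(p_u)=\infty$. On the other hand,
$\lambda(p_u^\gamma)\le\lambda(p_u)^\gamma<1/q$ for $\gamma>1$. So for $p<p_u$
we have $m(p)>0$ and $\tilde\chi(p)<\infty$.

For the upper bound, we first work at $p_u$. For non-negative functions on the
vertices, put
$\langle\phi,\phi'\rangle=\sum_{v,v'}\phi(v)\tau(v,v')\phi'(v')$. This is the
expectation of a sum over clusters of the product of the $\phi$-mass and the
$\phi'$-mass, so it obeys the Cauchy-Schwarz inequality. Let
$\phi_x(v)=\Delta(x,v)\tau(x,v)$. By the inequality
$2\Delta(o,v)\Delta(o,v')\le\Delta(o,v)^2+\Delta(o,v')^2$ and \eqref{eq:mtp},
\[
\langle\phi_o,\phi_o\rangle\le\sum_{v,v'}\tau(o,v)\tau(v,v')\tau(v',o)
=\sum_{v,v'}\phi_o(v)\phi_v(v')\phi_{v'}(o).
\]
At the cost of a factor $2$, assume that $r=\dist(o,v')\ge\dist(o,v)$. The
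last factor is then at most $C_\eps e^{\eps r}\beta^{-r/2}$, by Lemma
\ref{lem:apriori} and \eqref{eq:type}. For each $r$, the first two factors sum
to at most $C_\eps e^{3\eps r}$, by \eqref{eq:ball}. Hence
$\langle\phi_o,\phi_o\rangle<\infty$.

Let $\phi_x^r$ be the restriction of $\phi_x$ to the ball of radius $r$ about
$x$. For any vertex $z$,
\[
\langle\phi_o,\phi_z\rangle\le\langle\phi_o^r,\phi_z^r\rangle+
2\langle\phi_o,\phi_o\rangle^{1/2}
\langle\phi_o-\phi_o^r,\phi_o-\phi_o^r\rangle^{1/2}.
\]
The last term tends to $0$ as $r\to\infty$. For fixed $r$, the first term
tends to $0$ as $z\to\infty$. So we can fix $z\in L_0$ with
$\langle\phi_o,\phi_z\rangle\le\frac12$ at $p_u$, and hence at every
$p\le p_u$.

Now let $p<p_u$. Given $C(o)$, the probability that $z$ is connected to $y$
outside $C(o)$ is at least $\tau(z,y)-\sum_{v'\in C(o)}\tau(z,v')\tau(v',y)$.
With the tree-graph inequality, this gives
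\begin{multline*}
\PP(o\conn x,\ z\conn y,\ o\nconn z)\ge\tau(o,x)\tau(z,y)\\
-\sum_{v,v'}\tau(o,v)\tau(v,x)\tau(v,v')\tau(z,v')\tau(v',y).
\end{multline*}
Multiplying by $\Delta(o,x)\Delta(z,y)$ and summing, we get
\[
\E\bigl[|C(o)|_\Delta|C(z)|_\Delta;\,o\nconn z\bigr]\ge\tilde\chi^2/2 .
\]

Open the edges of a fixed path from $o$ to $z$ one at a time, and stop just
before $o$ and $z$ become connected. The next edge of the path then joins two
distinct clusters that contain $C(o)$ and $C(z)$. The modification has a
bounded cost in probability, and all edges are equivalent under
automorphisms. Therefore
\[
\sum_{o'\sim o}\E\bigl[|C(o)|_\Delta|C(o')|_\Delta;\,o\nconn o'\bigr]
\ge c\tilde\chi^2 .
\]
By Russo's formula and Fatou's lemma, the lower right derivative of
$\tilde\chi$ is at least
\[
\sum_w\sum_{w'\sim w}\sum_y
\Delta(o,y)\,\PP(o\conn w,\ w'\conn y,\ w\nconn w').
\]
Applying \eqref{eq:mtp} to the sum over $w$ turns this into the left side of
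the previous display. So the increasing function $-1/\tilde\chi$ has
derivative at least $c$ almost everywhere on $[p_0,p_u)$. Integrating gives
$1/\tilde\chi(p)\ge c\,(p_u-p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
The first claim follows from \eqref{eq:chim} and Lemma \ref{lem:chi}. The
second says that $\lambda(p_c)=1/\alpha$.

Suppose that $\alpha^Rt_R>1$ at $p_c$ for some $R$. Then the process of linked
vertices below $o$ is supercritical at some $p<p_c$, which is impossible; this
is the argument of \cite[Lemma 3.4]{PPS}. So $\lambda(p_c)\le1/\alpha$.

If the inequality were strict, then $e^{m(p_c)}>\sqrt{\alpha/\beta}$. Part (i),
\eqref{eq:type} and \eqref{eq:Psi} would give
\[
\E_{p_c}|C(o)|\le C\sum_{a,b,h}(\alpha/\beta)^{h/2}e^{-m(p_c)(h+2a+2b)}
<\infty .
\]
The untilted form of \eqref{eq:sprinkle} would then make the expected cluster
size finite at some $p'>p_c$, a contradiction.
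\end{proof}

\begin{note}\label{note:green}
The theorem can be restated as $\tau_p\asymp G_{m(p)}$, where
$G_m(x,y)=\sum_\gamma(2q\cosh m)^{-|\gamma|}$, the sum being over all walks
from $x$ to $y$. This is the Green function of simple random walk with weight
$(\alpha+\beta)/(2q\cosh m)$ per step. At $p_c$ the weight is $1$, and we get
the usual Green kernel, whose asymptotics were found by Brofferio and Woess
\cite{BW}. At $p_u$ the weight is the reciprocal of the spectral radius.

To check the restatement, let $\ell(x)=0$ and $\ell(y)=h$. Fix a sequence of
$n$ level changes that leads from $0$ to $h$ and has range $[-A,h+B]$. It is
followed by $q^n(\alpha/\beta)^{h/2}$ walks from $x$. Their endpoints are
equidistributed over the $\alpha^{A+h}\beta^B$ vertices on level $h$ of the
box. Thus
\[
G_m(x,y)=\sum_{A\ge a,\,B\ge b}\sigma(A,B,h)\,W(A,B,h),
\]
where $W$ is the total weight of the walks on $\Z$ from $0$ to $h$ with that
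range, each step having weight $1/(2\cosh m)$. Let $S=A+B+h$. If $S=0$ then
$W=1$. Otherwise, decompose the walk at its first visits to the two ends of
the range. The gambler's ruin formula gives
\[
W=2\cosh m\ \frac{[h+B][h+A+1]+[A][B+1]}{[S][S+1][S+2]}\asymp\Psi_m(A,B,h),
\]
and \eqref{eq:sum} applies.
\end{note}

\section{The lamplighter group}\label{sec:lamp}

Now let $\alpha=\beta$. Then $\G$ is a Cayley graph of the amenable group
$\Z_\alpha\wr\Z$ (see \cite{BW}), we have $\Delta\equiv1$, and Theorem
\ref{thm:main}(ii) gives $p_c=p_u$. Corollary \ref{cor:main} becomes
\[
\tau_{p_c}(x,y)\asymp\alpha^{-(a+b+h)}\,
\frac{(a+h+1)(b+h+1)}{(a+b+h+1)^3}.
\]
In \cite{PPS}, the possibility is raised of deducing from exponential decay at
$p_c$ that $\tau_p$ still tends to zero for some $p>p_c$. These graphs show
that no such implication holds for transitive graphs in general.

Our estimates also make the finiteness of critical clusters quantitative.

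\begin{theorem}\label{thm:arm}
On $\Gamma_{\alpha,\alpha}$, for all $n\ge1$,
\[
\PP_{p_c}\bigl(o\conn x\text{ for some $x$ with }\dist(o,x)\ge n\bigr)
\asymp n^{-2}.
\]
\end{theorem}

The same exponent was found on high-dimensional lattices by Kozma and Nachmias
\cite{KN}. For the upper bound we follow the method of \cite{DM,EGPS}, using
the derivative bound of \cite{OS}.

\begin{proof}
Let $\theta_n(p)$ be the probability that $C(o)$ meets $L_n\cup L_{-n}$. This
event forces the radius of $C(o)$ to be at least $n$, and it occurs whenever
the radius is at least $4n$. So it suffices to prove
$\theta_n(p_c)\asymp n^{-2}$. Let $Q$ be the box of $o$ in $[-n,n]$. Lemma
\ref{lem:ruin} gives $F^\pm\le C$, so by \eqref{eq:B3},
\begin{equation}\label{eq:vol}
\sum_{v\in Q}\tau_Q(o,v)\le Cn^2 .
\end{equation}

At $p_c$, let $N$ count the bottom vertices of $Q$ that are connected to $o$
in $Q$. Then $\E N=F^+(n,n)\ge c$. The tree-graph inequality, the bound
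$F^+\le C$ and \eqref{eq:vol} give $\E N^2\le Cn^2$. Hence
$\theta_n(p_c)\ge cn^{-2}$.

For the upper bound, explore the cluster of $o$ in $Q$ edge by edge, and let
$\mathcal W$ be the set of edges examined. The exploration determines the
event $A$ that defines $\theta_n$. Put $X=\sum_{e\in\mathcal W}(\omega_e-p)$,
where $\omega_e$ is the indicator that $e$ is open. This is the final value of
a martingale, so $\E X^2=p(1-p)\E|\mathcal W|\le Cn^2$ by \eqref{eq:vol}. The
unexamined edges are independent of the exploration, and therefore
\[
\theta_n'(p)=\frac{\E[X;A]}{p(1-p)}\le Cn\sqrt{\theta_n(p)}
\qquad\text{for }p\in[p_0,p_c].
\]
Splitting a path at its first visit to $L_n\cup L_{-n}$ gives
\[
\theta_{2n}(p)\le\bigl(F^-(n,n)+F^+(n,n)\bigr)\theta_n(p)
\le Ce^{-m(p)n}\theta_n(p_c).
\]
Take $p=p_c-Kn^{-2}$. By Theorem \ref{thm:main}(ii), we can fix $K$ so large
that $Ce^{-m(p)n}\le1/16$ for all large $n$. Integrating the derivative bound
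for $\theta_{2n}$ from $p$ to $p_c$, we obtain
\[
\sqrt{\theta_{2n}(p_c)}\le\tfrac14\sqrt{\theta_n(p_c)}+CK/n .
\]
So $n\sqrt{\theta_n(p_c)}$ is bounded along the powers of $2$, and by
monotonicity along all $n$.
\end{proof}

Our proofs use that $\tau_p(x,y)$ depends only on the type of $(x,y)$. They do
not apply to the second Cayley graph of the lamplighter group considered in
\cite{PPS}, in which the lamplighter either moves or switches a lamp. We do
not know whether exponential decay at $p_c$ holds for every generating set.

\begin{thebibliography}{EGPS25}

\bibitem[AN84]{AN} M.~Aizenman and C.~M. Newman. Tree graph inequalities and
critical behavior in percolation models. \emph{J. Statist. Phys.} 36, 1984.

\bibitem[BS96]{BS} I.~Benjamini and O.~Schramm. Percolation beyond $\Z^d$,
many questions and a few answers. \emph{Electron. Comm. Probab.} 1, 1996.

\bibitem[BW05]{BW} S.~Brofferio and W.~Woess. Green kernel estimates and the
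full Martin boundary for random walks on lamplighter groups and Diestel-Leader
graphs. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 41, 2005.

\bibitem[DL01]{DL} R.~Diestel and I.~Leader. A conjecture concerning a limit
of non-Cayley graphs. \emph{J. Algebraic Combin.} 14, 2001.

\bibitem[DM23]{DM} V.~Dewan and S.~Muirhead. Upper bounds on the one-arm
exponent for dependent percolation models. \emph{Probab. Theory Related
Fields} 185, 2023.

\bibitem[EGPS25]{EGPS} D.~van Engelenburg, C.~Garban, R.~Panis and F.~Severo.
One-arm exponents of high-dimensional percolation revisited. arXiv:2510.21595.

\bibitem[Gri99]{Grim} G.~Grimmett. \emph{Percolation}. Second edition,
Springer, 1999.

\bibitem[HP24]{HP} T.~Hutchcroft and M.~Pan. Dimension jump at the uniqueness
threshold for percolation in $\infty+d$ dimensions. arXiv:2412.15895.

\bibitem[Hut16]{H16} T.~Hutchcroft. Critical percolation on any
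quasi-transitive graph of exponential growth has no infinite clusters.
\emph{C. R. Math. Acad. Sci. Paris} 354, 2016.

\bibitem[Hut19]{H19} T.~Hutchcroft. Percolation on hyperbolic graphs.
\emph{Geom. Funct. Anal.} 29, 2019.

\bibitem[Hut20a]{H20} T.~Hutchcroft. Nonuniqueness and mean-field criticality
for percolation on nonunimodular transitive graphs. \emph{J. Amer. Math. Soc.}
33, 2020.

\bibitem[Hut20b]{HL2} T.~Hutchcroft. The $L^2$ boundedness condition in
nonamenable percolation. \emph{Electron. J. Probab.} 25, 2020.

\bibitem[KN11]{KN} G.~Kozma and A.~Nachmias. Arm exponents in high dimensional
percolation. \emph{J. Amer. Math. Soc.} 24, 2011.

\bibitem[Koz11]{Koz} G.~Kozma. The triangle and the open triangle.
\emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 47, 2011.

\bibitem[LS99]{LS} R.~Lyons and O.~Schramm. Indistinguishability of
percolation clusters. \emph{Ann. Probab.} 27, 1999.

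\bibitem[Ope26a]{OA1} OpenAI. No percolation at criticality on
quasi-transitive graphs. Preprint, github.com/openai/math, 2026.

\bibitem[Ope26b]{OA2} OpenAI. Nonuniqueness of percolation on nonamenable
quasi-transitive graphs. Preprint, github.com/openai/math, 2026.

\bibitem[OS07]{OS} R.~O'Donnell and R.~Servedio. Learning monotone decision
trees in polynomial time. \emph{SIAM J. Comput.} 37, 2007.

\bibitem[PPS06]{PPS} Y.~Peres, G.~Pete and A.~Scolnicov. Critical percolation
on certain nonunimodular graphs. \emph{New York J. Math.} 12, 2006.
arXiv:math/0501532.

\bibitem[PS26]{PS} R.~Panis and B.~Schapira. On reversing the Simon-Lieb
inequality in high-dimensional percolation. arXiv:2605.30299.

\bibitem[Tan19]{Tang} P.~Tang. Heavy Bernoulli-percolation clusters are
indistinguishable. \emph{Ann. Probab.} 47, 2019.

\end{thebibliography}

\end{document}
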